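# Dimer-Dimer Scattering Length and Ground-State Energy of a Dilute Composite Boson Gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a dilute gas of fermionic-atom dimers has ground-state energy density $n\mathcal E_1+2\pi\hbar^2a_sn^2/M+o(n^2)$ in the thermodynamic limit, where $a_s$ is the exact scattering length of the four-fermion problem. We also prove that $a_s$ is strictly positive. The two fermion species have equal masses and interact on a cubic lattice through any on-site attraction that binds a pair. Our estimates are uniform as the lattice spacing becomes small compared with the dimer size. No intermediate state is discarded and no condensate is assumed. The derivation rests on an operator identity that writes the Hamiltonian, measured from the dimer threshold, as a sum of positive quasi-local terms.

## I. Introduction

The scattering length of two composite bosons (cobosons) is important because it is expected to fix the energy of a dilute coboson gas. For elementary bosons with a repulsive potential, this expectation is a theorem of Dyson [1] and of Lieb and Yngvason [2]; lattice bosons are treated in Ref. [3]. To our knowledge, there is no corresponding theorem for dimers made of two fermionic atoms.

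The difficulty is that the only microscopic interaction is attractive. Dimers repel through fermion exchange alone, so the positive potential on which the bosonic proofs rely is missing. One must also exclude states in which the atoms lower their energy by forming clusters of any size.

Most previous work concerns two dimers. For equal fermion masses and a dimer size $a$, the Born approximation gives $a_s=2a$ [4], a ladder summation gives $0.75a$ [5], and the complete four-body equations give $0.60a$ [6,7]. Deltuva refined this numerical value to $0.5986(5)a$ [8]. Shiau, Combescot and Chang [9] obtained $a_s$ from the ground-state energy of two pairs in a large volume $L^3$,

$$\mathcal E_2-2\mathcal E_1\simeq\frac{4\pi\hbar^2a_s}{ML^3},\tag{1}$$

where $\mathcal E_1$ and $M$ are the dimer energy and mass. They derived Eq. (1) by counting powers of $L$, and found $0.64a$ by keeping only the relative-motion ground state in the intermediate states.

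For the gas, Leyronas and Combescot [10] obtained the bosonic equation of state, including its Lee-Huang-Yang term, from a diagrammatic expansion about an assumed condensate. The low-density limit of the BCS functional is known rigorously [11], but this functional only contains the Born value of $a_s$. For the full Hamiltonian, Moser and Seiringer [12] proved the stability of two pairs with zero-range interactions. Goto [13] recently used spin-reflection positivity [14] to prove $\mathcal E_N\ge N\mathcal E_1$ for equal masses and any number $N$ of pairs, both on the lattice and at zero range. The same work gives the zero-range energy density as $n\mathcal E_1+O(n^{5/3})$. These bounds do not show that the interaction energy is nonzero.

Here we prove Eq. (1) and extend it to a finite pair density $n=N/L^3$:

$$\lim_{L\to\infty}\frac{\mathcal E_N-N\mathcal E_1}{L^3}=\frac{2\pi\hbar^2a_s}{M}\,n^2\,[1+o(1)],\qquad na^3\to0.\tag{2}$$

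We use equal masses and an on-site attraction, which is the cold-atom potential of Ref. [9] with its momentum cutoff replaced by the Brillouin zone. As the lattice spacing goes to zero at fixed $a$, the error in Eq. (2) stays uniformly small and $a_s/a$ stays bounded away from zero.

Section II gives the operator identity and its local consequences. Section III expresses the scattering length through a minimum principle. Section IV derives Eqs. (1) and (2), and transfers the lower bound to the zero-range Hamiltonian. The longer estimates are in the appendices.

## II. The Hamiltonian as a sum of positive terms

### A. Model and notation

We consider two species $\sigma=\uparrow,\downarrow$ of mass $m$ on a three-dimensional cubic lattice of spacing $\varepsilon$. We define $a$ by $\mathcal E_1=-\hbar^2/ma^2$ and set $\hbar=m=a=1$. Each attraction that binds a pair then corresponds to one value of $\varepsilon$. We fix an arbitrary $\varepsilon_0\ge1$ and take $\varepsilon\le\varepsilon_0$.

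Constants $C$ and all error terms are uniform in $\varepsilon$. The one exception is the limit $L\to\infty$ of the periodic sample, which is taken first, at fixed $\varepsilon$. We do not display the exponentially small differences between periodic and infinite-lattice kernels.

We write $\int dx=\varepsilon^3\sum_x$, and $\int_p=\int d^3p/(2\pi)^3$ over the Brillouin zone. Let $X=1-\nabla^2$, with the nearest-neighbor Laplacian, and let $w=X^{-1}$. For a function $f$ of $X$, $f_p$ is its value at momentum $p$ and $f_x=f\delta_x$ is its kernel centered at $x$. The operator $c_\sigma(f_x)=\int dz\,f_x(z)c_{z\sigma}$ has norm $\|f_x\|$. We denote by $d\Gamma(k)$ the one-body operator $k$ summed over all atoms, by $\mathcal N$ the atom number, and by $O[\Psi]$ the expectation $\langle\Psi|O|\Psi\rangle$.

Measured from the dimer threshold, the Hamiltonian is

$$K=H-\tfrac12\mathcal E_1\mathcal N=\tfrac12d\Gamma(X)-\frac1v\int dx\,b_x^\dagger b_x,\qquad b_x=v\,c_{x\downarrow}c_{x\uparrow},\tag{3}$$

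with $1/v=\int_pw_p$. The dimer wave function is proportional to $w$. Its squared norm $Z=\int_pw_p^2$ lies between $1/C$ and $C$, and $v\le C$.

We will use the orbitals $\gamma_{sx}=e^{-sX}\delta_x$ and $f_{sx}=X\gamma_{sx}=-\partial_s\gamma_{sx}$, for $s>0$. In the Brillouin zone, $X_p-1\ge p^2/C$, $|\partial X_p|\le C|p|$, and $|\partial^jX_p|\le C_j\varepsilon^{j-2}$ for $j\ge2$. Differentiation in momentum space therefore gives, for every integer $q\ge0$,

$$\big\||z-x|^q\gamma_{sx}\big\|+(s+\varepsilon^2)\big\||z-x|^qf_{sx}\big\|\le C_q(s+\varepsilon^2)^{q/2-3/4}e^{-s/2}.\tag{4}$$

Hence the tail of $w_x=\int_0^\infty\gamma_{sx}\,ds$ beyond a distance $D$ has norm $O(D^{-q})$ for every $q$. The same holds in trace norm for the tail of

$$k_x=\int_0^\infty ds\,|f_{sx}\rangle\langle f_{sx}|.$$

In a cube of side $R$, we call an error *negligible* if it is $O(R^{-q})$ for every $q$.

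### B. Operator identity

We introduce

$$Q_{sx\uparrow}=c_\uparrow(f_{sx})-c_\downarrow^\dagger(\gamma_{sx})b_x,\qquad Q_{sx\downarrow}=c_\downarrow(f_{sx})+c_\uparrow^\dagger(\gamma_{sx})b_x,$$

and the nonnegative operator

$$h_x=\sum_\sigma\int_0^\infty ds\,\Big[Q_{sx\sigma}^\dagger Q_{sx\sigma}+b_x^\dagger c_\sigma^\dagger(\gamma_{sx})c_\sigma(\gamma_{sx})b_x\Big].\tag{5}$$

Squares of similar cubic operators were used by Christiansen [15] to bound two-body density matrices.

Expanding Eq. (5) gives three types of terms. Those without $b_x$ add up to $d\Gamma(k_x)$. The cross terms are

$$\int_0^\infty ds\,\partial_s\big[c_\uparrow^\dagger(\gamma_{sx})c_\downarrow^\dagger(\gamma_{sx})\big]b_x+{\rm h.c.}=-\frac2v\,b_x^\dagger b_x.$$

The remaining terms combine into anticommutators and give $2\int_0^\infty ds\,\|\gamma_{sx}\|^2\,b_x^\dagger b_x=b_x^\dagger b_x/v$. Since $\int dx\,k_x=X/2$, we obtain

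$$h_x=d\Gamma(k_x)-\frac1v\,b_x^\dagger b_x\ge0,\qquad K=\int dx\,h_x.\tag{6}$$

This identity holds for any numbers of atoms, and it contains the lattice bound $\mathcal E_N\ge N\mathcal E_1$ of Ref. [13]. The last term of Eq. (5) is an explicit repulsion between a pair at $x$ and any atom near it.

### C. Local relations

For two sites with $|x-y|\le10\varepsilon_0$, we write $O\approx O'$ when

$$\|(O-O')\Psi\|^2\le C\,(h_x+h_y)[\Psi]\quad\text{for all }\Psi.$$

Such relations can be added, and multiplied on the left by uniformly bounded operators. For relations involving one site, we take $y=x$.

We call *profile* an orbital $\zeta_x=\int ds\,\eta(s)f_{sx}$, where $\eta$ is real, smooth and compactly supported in $(0,\infty)$. Constants may depend on $\eta$. A profile is bounded and decays faster than any power of the distance. Since $\zeta_x=\int ds\,\eta'(s)\gamma_{sx}$, Eq. (5) and the Cauchy-Schwarz inequality give

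$$c_\uparrow(\zeta_x)\approx c_\downarrow^\dagger(w\zeta_x)b_x,\qquad c_\downarrow(\zeta_x)\approx-c_\uparrow^\dagger(w\zeta_x)b_x,\qquad c_\sigma(\zeta_x)b_x\approx0.\tag{7}$$

Multiplying on the left by the destruction operator of a second profile, we find

$$c_\sigma(\zeta'_x)c_\sigma(\zeta_x)\approx0,\qquad c_\downarrow(\zeta'_x)c_\uparrow(\zeta_x)\approx\langle\zeta'_x|w|\zeta_x\rangle\,b_x.\tag{8}$$

We now fix a profile with $\eta\ge0$ and $\langle\zeta_x|w|\zeta_x\rangle=1$, and set $d_x=c_\downarrow(\zeta_x)c_\uparrow(\zeta_x)$. These pair operators are bounded and commute with each other. They obey $d_x^2=0$ and $\int dx\,d_x^\dagger d_x\le C\mathcal N$. Moreover (see Appendix I),

$$d_x\approx b_x,\qquad d_x\approx d_y.\tag{9}$$

The energy above threshold thus controls the gradient of a hard-core pair field, however many other atoms are nearby.

## III. Coboson-coboson scattering length

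Let $W^\dagger=Z^{-1/2}\int dx\,c_{x\uparrow}^\dagger c_\downarrow^\dagger(w_x)$, which creates a dimer at rest with unit density. Equation (5) gives $h_xW^\dagger|0\rangle=0$. For the two-dimer state $\psi_0=\frac12W^{\dagger2}|0\rangle$, the double commutator of Eq. (6) with $W^\dagger$ then yields

$$S_x\equiv h_x\psi_0=\frac1Z\,b_x^\dagger c_\uparrow^\dagger(w_x)c_\downarrow^\dagger(w_x)|0\rangle,\qquad\frac{g_B}2\equiv h_x[\psi_0]=\frac1{Z^2}\int_pw_p^3-v.\tag{10}$$

Here $g_B\le C$ is the Born coupling. It tends to $4\pi$ as $\varepsilon\to0$, which corresponds to $a_s=2a$. Positivity of $h_x$ gives, for any two-pair state $\phi$,

$$|\langle S_x|\phi\rangle|^2\le\tfrac12g_B\,h_x[\phi].\tag{11}$$

We include all repeated scatterings by minimizing over a correction to $\psi_0$:

$$\frac{g_R}2=\frac{g_B}2+\frac1{R^3}\min_\phi\Big\{K[\phi]+2\,{\rm Re}\int dx\,\langle S_x|\phi\rangle\Big\}.\tag{12}$$

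The minimum runs over all two-pair states whose four atoms lie in a cube $\Box$ of side $R$. Only sites $x\in\Box$ contribute to the last integral. So Eq. (11) shows that $0\le g_R\le g_B$, and that a minimizer $\phi_R$ has $K[\phi_R]\le CR^3$.

Let $N_\Box$ be half the number of atoms in $\Box$, and let $B_\Box$ be $R^{-3/2}W$ with both atoms restricted to $\Box$. If a pair destruction operator $O$ has its kernel in $\Box$, with Hilbert-Schmidt norm at most 1, the singular-value decomposition of the kernel gives $O^\dagger O\le N_\Box$ and $[O,O^\dagger]\le1$. Hence

$$B_\Box^\dagger B_\Box\le N_\Box,\qquad B_\Box^{\dagger2}B_\Box^2\ge(B_\Box^\dagger B_\Box)^2-B_\Box^\dagger B_\Box.\tag{13}$$

We need two properties of $g_R$, both derived in Appendix III.

(i) Let $h^\circ$ be the integral of $h_x$ over the sites of $\Box$ at distance at least $R^{0.95}$ from its boundary. For every two-pair state $\Psi$ in $\Box$,

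$$h^\circ[\Psi]\ge\frac{g_R}{2R^3}\,|\langle0|B_\Box^2|\Psi\rangle|^2-o(R^{-3})\|\Psi\|^2.\tag{14}$$

(ii) The limit $g=\lim_{R\to\infty}g_R$ exists. Uniformly in $\varepsilon$,

$$g\le g_R\le g+o(1),\qquad\|\phi_R\|^2+\int dx\,\|b_x\phi_R\|^2\le C_R.\tag{15}$$

We define the scattering length by $g=4\pi a_s/M$. Section IV E shows that this agrees with Eq. (1).

## IV. Ground-state energy

Let $e(n)$ denote the left side of Eq. (2). For a finite-range lattice Hamiltonian, this limit exists and is convex in $n$, by the standard gluing of large boxes [16]. Trial states with equal populations of the two species and mean pair density $n$ therefore give upper bounds on $e(n)$.

### A. Upper bound

We tile the sample with cubes of fixed side $R$, place a small amplitude of $\phi_R$ in each cube, and apply the Bogoliubov transformation that creates the dimer condensate. This trial state gives (see Appendix IV)

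$$e(n)\le\tfrac12g_Rn^2+C_Rn^{5/2}.\tag{16}$$

With Eq. (15), it follows that $e(n)\le\frac12gn^2+o(n^2)$.

### B. Pairing in the ground state

From now on, $\Psi$ is a normalized ground state of definite total momentum. Then $e=h_x[\Psi]$ does not depend on $x$, and $e\le Cn^2$. Since $X\ge1$,

$$\int_0^T4sX^2e^{-2sX}ds\ge1-(1+2T)e^{-2T}.\tag{17}$$

We insert $c_\uparrow(f_{sx})=Q_{sx\uparrow}+c_\downarrow^\dagger(\gamma_{sx})b_x$ into $\int_0^T4s\|c_\uparrow(f_{sx})\Psi\|^2ds$ and use $\int_0^\infty4s\|\gamma_{sx}\|^2ds=Z$. The triangle inequality gives

$$\sqrt{n\,[1-(1+2T)e^{-2T}]}\le2\sqrt{Te}+\sqrt Z\,\|b_x\Psi\|.$$

Taking $T=n^{-1/2}$ and using Eq. (9), we obtain $Z\|d_x\Psi\|^2\ge n[1-o(1)]$. We also have $\|d_x\Psi\|^2\le Cn$.

Let $R\to\infty$, and let $\Box$ and a site $y$ lie in a common cube of side $\ell=o(n^{-1/2})$. We claim that

$$\big\|(B_\Box-\sqrt{ZR^3}\,d_y)\Psi\big\|^2=o(nR^3).\tag{18}$$

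To show this, we fix $\delta>0$ and choose a profile $\zeta'$ with $\int_p(\zeta_p'^2-w_p)^2\le\delta^2$. A smooth truncation of $\eta(s)=2\sqrt{s/\pi}$ achieves this uniformly in $\varepsilon$. Let $O$ be the integral of $c_\downarrow(\zeta'_x)c_\uparrow(\zeta'_x)$ over the sites of $\Box$ farther than $\sqrt R$ from its boundary.

Restricting the orbitals to $\Box$ changes $O$ negligibly. Its kernel then differs from that of $\sqrt{ZR^3}B_\Box$ by at most $\delta R^{3/2}+C_\delta R^{5/4}$ in Hilbert-Schmidt norm. Therefore

$$\|(O-\sqrt{ZR^3}B_\Box)\Psi\|\le[\delta+o(1)]R^3\sqrt n.$$

On the other hand, Eq. (9) used along a path gives $\|(d_x-d_y)\Psi\|\le C\ell\sqrt e=o(\sqrt n)$. Together with Eq. (8) and $\langle\zeta'_x|w|\zeta'_x\rangle=Z+O(\delta)$, this gives

$$\|(O-ZR^3d_y)\Psi\|\le[C\delta+o(1)]R^3\sqrt n.$$

Since $\delta$ is arbitrary, Eq. (18) follows. With the lower bound on $\|d_y\Psi\|$, it implies

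$$0\le(N_\Box-B_\Box^\dagger B_\Box)[\Psi]=o(nR^3).\tag{19}$$

Thus, on scales well between the dimer size and the healing length $n^{-1/2}$, almost all atoms belong to dimers at rest.

### C. Absence of clusters

We take $nR^3$ of order one and set $F=(N_\Box+2)^{-1/2}$, so that $\|FB_\Box\|\le1$. Let $G$ be a cubic grid of sites, with spacing between $\varepsilon_0$ and $2\varepsilon_0$, filling the concentric cube of side $R/2$.

For $x\in G$, the tail of $\zeta_x$ outside $\Box$ is negligible, and $\sum_{x\in G}|\zeta_x\rangle\langle\zeta_x|\le C$. Hence $\sum_{x\in G}\|Fd_x\Phi\|^2\le C\|\Phi\|^2$ for every state $\Phi$.

In three dimensions, the effective resistance between two sites of a cubic grid is bounded independently of the grid size. That is, $|u_x-u_y|^2\le C\sum_{\langle zz'\rangle}|u_z-u_{z'}|^2$, where the sum runs over bonds. Using $d_x^2=0$ and then Eq. (9), we find for $y\in G$

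$$\begin{aligned}\sum_{x\in G}\|Fd_xd_y\Psi\|^2&=\sum_{x\in G}\|Fd_x(d_y-d_x)\Psi\|^2\\&\le C\sum_{\langle zz'\rangle}\sum_{x\in G}\|Fd_x(d_z-d_{z'})\Psi\|^2\le CR^3e.\end{aligned}$$

The average $\bar d$ of $d_x$ over $G$ therefore obeys $\|F\bar d\|^2\le C/R^3$ and $\|F\bar d\,d_y\Psi\|^2\le Ce$. Since $\bar d$ commutes with $B_\Box$, two applications of Eq. (18) give $FB_\Box^2\Psi=ZR^3F\bar d\,d_y\Psi+o(1)$.

In each sector of fixed $N_\Box$, Eq. (13) gives

$$B_\Box^{\dagger2}F^2B_\Box^2\ge(N_\Box-1)_+-2(N_\Box-B_\Box^\dagger B_\Box),$$

where $(\cdot)_+$ is the positive part. With Eq. (19), we arrive at

$$(N_\Box-1)_+[\Psi]\le CR^6e+o(1).\tag{20}$$

For $nR^3\to2$, the left side is at least $1-o(1)$, so $e\ge n^2/C$. Comparison with the upper bound gives

$$1/C\le g\le g_B.\tag{21}$$

The scattering length is therefore strictly positive, uniformly in the lattice spacing.

### D. Lower bound

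As in Ref. [2], we divide the sample into cubes. We proceed in three steps.

(i) *Energy in one cube.* Positivity of $h_x$ gives $R^3e\ge h^\circ[\Psi]$. By the trace-norm bound of Sec. II A, restricting each $k_x$ to $\Box$ changes $h^\circ$ negligibly in operator norm. The restricted operator acts only on the atoms in $\Box$ and conserves their numbers. It is nonnegative, being a compression of $h^\circ$. We use Eq. (14) in its two-pair sector and drop the other sectors. With $P_\Box$ the projector on states having no atom in $\Box$, this gives

$$R^6e\ge\tfrac12g\,\|P_\Box B_\Box^2\Psi\|^2-o(1).\tag{22}$$

(ii) *Pairs in a large cube.* We take a cube of side $\ell$ with $n\ell^3\to\nu$, and denote its operators by $N_*$ and $B_*$. Dividing it into $j$ equal cubes and summing Eq. (20) gives $(N_*-j)_+[\Psi]\le C\nu^2/j+o(1)$.

Let $\Psi'$ be the projection of $\Psi$ on $N_*\le2j$. On the complementary subspace, $B_*^\dagger B_*\le N_*\le2(N_*-j)$. Equations (19) and (13) then yield

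$$\nu'\equiv\|B_*\Psi'\|^2\ge\nu-C\nu^2/j-o(1),\qquad\|B_*^2\Psi'\|^2\ge\nu'^2-\nu'.$$

(iii) *Pairs in small cubes.* We now divide the same large cube into $J>4j$ equal cubes $\Box$. Equation (18) gives $B_\Box\Psi=J^{-1/2}B_*\Psi+o(1)$. The two operators commute, lower $N_*$ by one, and are bounded by $\sqrt{2j}$ when $N_*\le2j$. Hence $B_\Box^2\Psi'=J^{-1}B_*^2\Psi'+o(1)$.

When $N_*\le2j$, at least $J-4j$ of the small cubes are empty. Since different $N_*$ sectors are orthogonal,

$$\sum_\Box\|P_\Box B_\Box^2\Psi\|^2\ge\sum_\Box\|P_\Box B_\Box^2\Psi'\|^2\ge\frac{J-4j}{J^2}(\nu'^2-\nu')-o(1).$$

Summing Eq. (22) over these cubes, for which $nR^3\to\nu/J$, we obtain

$$\frac e{n^2}\ge\frac g2\Big(1-\frac{4j}J\Big)\frac{\nu'^2-\nu'}{\nu^2}-o(1).$$

We let $n\to0$, and then send $J$, $j$ and $\nu$ to infinity in that order. With Eqs. (15), (16) and (21), this gives $e(n)=\frac12gn^2[1+o(1)]$ uniformly in $\varepsilon\le\varepsilon_0$, which proves Eq. (2).

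### E. Two pairs

We now fix $\varepsilon$ and take $N=2$. We tile the sample with cubes of fixed side $R$ and add to $\psi_0$ a copy of $\phi_R$ in each cube. The resulting state has squared norm $\frac12L^6[1+o(1)]$ and energy $\frac12g_RL^3[1+o(1)]$. As $R$ is arbitrary, $\limsup L^3(\mathcal E_2-2\mathcal E_1)\le g$.

The argument of Sec. IV B then applies with $n=2/L^3$ and $\Box$ equal to the whole sample. Equations (19) and (13) give $\|B_\Box^2\Psi\|^2\ge2-o(1)$, and Eq. (14) gives the opposite inequality. Hence

$$\lim_{L\to\infty}L^3(\mathcal E_2-2\mathcal E_1)=g,\tag{23}$$

which proves Eq. (1).

### F. Zero-range interaction

Because the error is uniform, Eq. (2) holds for any limit of the lattice equation of state as $\varepsilon\to0$. Its lower bound also holds for the zero-range model defined directly in the continuum.

That model [13] has states $\psi=\varphi+G_\mu\Gamma^\dagger\xi$, with $\varphi\in H^1$ and $\xi\in H^{1/2}$. Here $H_0$ is the kinetic energy, $G_\mu=(H_0+\mu)^{-1}$ with $\mu>0$, and $\Gamma$ restricts a function to the contact planes. The energy is

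$$\|(H_0+\mu)^{1/2}\varphi\|^2-\mu\|\psi\|^2+\mathcal T[\xi].$$

The form $\mathcal T$ is continuous on $H^{1/2}$. When $\xi$ has a smooth, compactly supported Fourier transform, $\mathcal T[\xi]$ is the $\varepsilon\to0$ limit of the lattice form $(v^{-1}-\Gamma G_\mu\Gamma^\dagger)[\xi]$ (Proposition 3.1 of Ref. [13]).

On the lattice, the same energy expression equals $H[\psi]+v\|\Gamma\psi-\xi/v\|^2\ge H[\psi]$. By density, every continuum state confined to a cube of side $L$ is thus a norm limit of lattice states whose energies are asymptotically no larger.

We cut these lattice states off within a unit distance outside the cube. The IMS localization error [17] vanishes in the limit, and the discarded part has $K\ge0$. Tiling space with the cut-off states gives trial states for $e(n)$. The continuum energy density is therefore at least

$$n\mathcal E_1+\tfrac12\bar g\,n^2[1-o(1)],\qquad\bar g=\limsup_{\varepsilon\to0}g>0.\tag{24}$$

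This adds a strictly positive interaction term to the lower bound of Ref. [13].

## V. Conclusion

For equal fermion masses and any binding on-site attraction, the two-pair energy defines a strictly positive scattering length, and this same length fixes the interaction energy of the dilute gas. The decomposition (6) makes the proof possible by turning an attractive Hamiltonian into a sum of positive terms, which can be kept or dropped region by region.

We have not sharpened the numerical value of Ref. [8], nor reached the Lee-Huang-Yang term. We have not proved that the lattice $a_s$ converges as $\varepsilon\to0$, and for the model defined directly in the continuum we have proved only the lower bound (24). Equal masses and a contact interaction are essential to Eq. (6), so heteronuclear dimers and excitons remain open.

## Appendix I: Derivation of Eq. (9)

The first relation is a special case of Eq. (8). For the second, we take the profiles $\zeta^{(k)}=e^{-k\tau X}\zeta$ with $k=1,2$, and set $A_{kl}=\langle\zeta_x^{(k)}|w|\zeta_y^{(l)}\rangle$. Rescaling $p\to p/\sqrt\tau$ shows that, for large $\tau$,

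$$A_{kl}=\zeta_{p=0}^2\,e^{-(k+l)\tau}\,[4\pi(k+l)\tau]^{-3/2}\,[1+o(1)],$$

uniformly for $\varepsilon\le\varepsilon_0$ and $|x-y|\le10\varepsilon_0$. Since $8^{-3/2}\ne9^{-3/2}$, we can fix $\tau$ so that $A_{11}$ and $\det A$ are bounded away from zero.

Let $c_k=c_\uparrow(\zeta_x^{(k)})$. Equation (8) gives $c_1c_2\approx0$. Using Eq. (7) and $b_y\approx d_y$, we get

$$\begin{aligned}0&\approx-c_\downarrow(\zeta_y^{(l)})c_1c_2=-c_1c_2\,c_\downarrow(\zeta_y^{(l)})\approx c_1c_2\,c_\uparrow^\dagger(w\zeta_y^{(l)})d_y\\&=(A_{2l}c_1-A_{1l}c_2)d_y+c_\uparrow^\dagger(w\zeta_y^{(l)})d_y\,c_1c_2.\end{aligned}$$

The last term is $\approx0$. Inverting $A$ gives $c_\uparrow(\zeta_x^{(k)})d_y\approx0$. The same holds for the other species, and with $x$ and $y$ exchanged. We can therefore evaluate one operator in two ways:

$$\begin{aligned}c_\downarrow(\zeta_x^{(1)})c_\uparrow(\zeta_y^{(1)})&\approx c_\downarrow(\zeta_x^{(1)})c_\downarrow^\dagger(w\zeta_y^{(1)})d_y\approx A_{11}d_y,\\-c_\uparrow(\zeta_y^{(1)})c_\downarrow(\zeta_x^{(1)})&\approx c_\uparrow(\zeta_y^{(1)})c_\uparrow^\dagger(w\zeta_x^{(1)})d_x\approx A_{11}d_x.\end{aligned}$$

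The left sides are equal, so $d_x\approx d_y$.

## Appendix II: Estimates for two-pair states

Let $\phi$ be a two-pair state of finite support, and let $u_\phi(x,y)=\langle0|d_xd_y|\phi\rangle$. We denote a configuration of the four atoms by $\mathbf z$ and its diameter by $\rho$. We set $D=R^{0.95}$ and call $\Box_k$ the set of sites of $\Box$ at distance at least $kD$ from its boundary, so that $h^\circ=\int_{\Box_1}h_x\,dx$. A configuration is "in $\Box_k$" when all four atoms are.

*Hardy inequality.* The function $u_\phi$ is symmetric. Equation (9) and $\int d_y^\dagger d_y\,dy\le C\mathcal N$ give

$$\int dy\iint_{|x-x'|\le10\varepsilon_0}dx\,dx'\,|u_\phi(x,y)-u_\phi(x',y)|^2\le CK[\phi].$$

If $x$ and $x'$ are restricted to $\Box_1$, we may replace $K$ by $h^\circ$. Divide space into cells of side between $\varepsilon_0$ and $3\varepsilon_0$. The left side controls the variance of $u_\phi$ within each cell and the differences between neighboring cell averages. The discrete Hardy inequality in three dimensions then gives

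$$\iint dx\,dy\,\frac{|u_\phi(x,y)|^2}{1+|x-y|^2}\le CK[\phi].\tag{A1}$$

In a cube, the Hardy inequality contains an extra term $CR^{-2}\iint|u_\phi|^2$, which the Poincaré inequality controls when the mean vanishes. So Eq. (A1) also holds on $\Box_1\times\Box_1$, with $h^\circ$ in place of $K$, if $u_\phi$ has zero mean there.

*Localization.* Let $\vartheta^2+\bar\vartheta^2=1$, where $\vartheta$ and $\bar\vartheta$ are symmetric functions of $\mathbf z$ whose nearest-neighbor difference quotients are bounded by $\lambda(\mathbf z)$. The IMS formula [17] and $K\ge0$ give

$$K[\vartheta\phi]\le K[\vartheta\phi]+K[\bar\vartheta\phi]\le K[\phi]+C\|\lambda\phi\|^2.\tag{A2}$$

If $\vartheta$ and $1-\bar\vartheta$ are supported in $\Box_2$, then $K-h^\circ$ is negligible on $\vartheta\phi$ and on $(1-\bar\vartheta)\phi$. Since $h^\circ\ge0$, the bound on $K[\vartheta\phi]$ then holds with $h^\circ[\phi]$ in place of $K[\phi]$, up to a negligible multiple of $\|\phi\|^2$. For a single function $0\le\vartheta\le1$, we apply these bounds to $\vartheta/2$, at the cost of a constant factor.

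*Control by the dimer amplitude.* Let $0\le\vartheta\le1$, with $|\vartheta(\mathbf z)-\vartheta(\mathbf z')|\le\lambda(\mathbf z)|\mathbf z-\mathbf z'|$ for all $\mathbf z'$. Write $\vartheta(x,y)$ for its value when one pair is at $x$ and the other at $y$. Then

$$\|\vartheta\phi\|^2\le C\Big(K[\vartheta\phi]+\|\lambda\phi\|^2+\iint\vartheta(x,y)^2|u_\phi|^2\Big).\tag{A3}$$

We first prove this for $\vartheta=1$. Equation (17) with $T=1$ shows that $\int dy\int_0^18s\|c_\uparrow(f_{sy})\Phi\|^2ds$ bounds the expected number of $\uparrow$ atoms in any state $\Phi$. For $\Phi=\phi$, Eqs. (5) and (9) give

$$\|\phi\|^2\le CK[\phi]+C\int dx\,\|d_x\phi\|^2.$$

We apply the same bound to $\Phi=d_x\phi$. Since $c_\uparrow(\zeta_x)d_x=0$, we can write

$$c_\uparrow(f_{sy})d_x=d_xQ_{sy\uparrow}+c_\downarrow^\dagger(\gamma_{sy})d_xb_y-\langle\zeta_x|\gamma_{sy}\rangle\,c_\uparrow(\zeta_x)(b_y-d_x).$$

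After integration over $x$, $y$ and $s$, the first term contributes at most $CK[\phi]$, and the second at most $CK[\phi]+C\iint|u_\phi|^2$. For the third, Eq. (9) used along a path gives $\int dx\,\|(b_{x+z}-d_x)\phi\|^2\le C(1+|z|)^2K[\phi]$. The overlap in front decays faster than any power of $|z|$, so this term also contributes at most $CK[\phi]$.

For general $\vartheta$, we apply this result to $\vartheta\phi$. The rapid decay of $\zeta$ and the Schur test give $\iint|u_{\vartheta\phi}-\vartheta u_\phi|^2\le C\|\lambda\phi\|^2$, which proves Eq. (A3).

Finally, we choose $\vartheta=(1+\rho/R)^{-1}$, for which $\lambda=C\vartheta/R$. For large $R$, the term $\|\lambda\phi\|^2$ can be absorbed in the left side. Equations (A1)–(A3) then give

$$\|(1+\rho/R)^{-1}\phi\|^2\le CR^2K[\phi].\tag{A4}$$

## Appendix III: Derivation of Eqs. (14) and (15)

### A. Equation (14)

Let $\|\Psi\|=1$. Since $|\langle0|B_\Box^2|\Psi\rangle|^2\le2$, we may assume $h^\circ[\Psi]\le g_B/R^3$.

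The restriction of $\psi_0$ to the cube is $\psi_\Box=\frac12R^3B_\Box^{\dagger2}|0\rangle$. On $\Box_1\times\Box_1$, the function $u_{\psi_\Box}$ is bounded and approaches $1/Z$ at large separation, so its mean is $1/Z+o(1)$. The mean of $u_\Psi$ is $O(R^{-3})$. We can thus write

$$\Psi=\alpha\psi_\Box+\chi,\qquad|\alpha|\le CR^{-3},$$

where $u_\chi$ has zero mean.

The part of $\psi_0$ with exactly one atom outside $\Box$ has norm $O(R^3)$. For $x\in\Box_1$, it is coupled to states in $\Box$ only through the tails of $k_x$. Up to a negligible error, we therefore have

$$h^\circ[\Psi]=\tfrac12g_B|\alpha|^2|\Box_1|+2\,{\rm Re}\,\alpha^*\!\int_{\Box_1}\!dx\,\langle S_x|\chi\rangle+h^\circ[\chi].\tag{A5}$$

The triangle inequality gives $\|\chi\|\le C$ and $h^\circ[\chi]\le CR^{-3}$. Let $0\le\vartheta\le1$ be supported in $\Box_2$, with Lipschitz constant $C/r$ and $r\le D$. Appendix II gives

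$$\iint_{\Box_1\times\Box_1}\frac{|u_\chi|^2}{1+|x-y|^2}\le\frac C{R^3},\qquad\|\vartheta\chi\|^2\le\frac C{r^2}+C\iint\vartheta^2|u_\chi|^2.\tag{A6}$$

(i) *Overlap.* We take $r=D$ and $\vartheta=1$ in $\Box_3$. Equation (A6) shows that the part of $\chi$ in $\Box_3$ has squared norm $O(1/R)$. The part of $B_\Box^{\dagger2}|0\rangle$ not in $\Box_3$ has squared norm $O(D/R)$. Hence

$$|\langle0|B_\Box^2|\Psi\rangle|\le|\alpha|R^3+o(1).\tag{A7}$$

(ii) *Cutoff.* The interval $[R^{0.8},R^{0.9}]$ contains of order $\ln R$ powers of two. By Eq. (A6), one of them, $r$, satisfies

$$\iint_{r/4\le|x-y|\le4r}|u_\chi|^2\le\frac{Cr^2}{R^3\ln R},$$

with $x,y\in\Box_1$. The second inequality of Eq. (A6) then bounds the squared norm of $\chi$ in $\Box_3$. The bound is $C(r^{-2}+r^2R^{-3}/\ln R)$ on $r/2\le\rho\le3r$, and $C(r^{-2}+r^2R^{-3})$ on $\rho\le3r$.

Let $\theta=\sin(\pi\theta_1\theta_2/2)$. Here $\theta_1$ decreases linearly from 1 to 0 as $\rho$ goes from $r$ to $2r$. The function $\theta_2$ equals 1 in $\Box_5$, is supported in $\Box_4$, and has Lipschitz constant $C/D$. Equation (A2), in its $h^\circ$ form, gives

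$$K[\theta\chi]\le h^\circ[\chi]+C\Big(\frac1{r^4}+\frac1{R^3\ln R}+\frac{r^2}{D^2R^3}\Big)=h^\circ[\chi]+o(R^{-3}).$$

(iii) *Linear term.* For $x\in\Box_6$, Eq. (10) bounds $|\langle S_x|(1-\theta)\chi\rangle|$ by $C\|b_x\chi\|$ times the norm of the tail of $w_x$ beyond $r/2$. Since $\int_{\Box_6}\|b_x\chi\|^2dx\le C$ by Eq. (9), the total is negligible. For both $\chi$ and $\theta\chi$, Eq. (11) bounds the integral over $\Box_1\setminus\Box_6$ by $C(R^2D)^{1/2}R^{-3/2}=o(1)$. Therefore

$$\int_{\Box_1}dx\,\langle S_x|\chi\rangle=\int dx\,\langle S_x|\theta\chi\rangle+o(1).$$

We insert (ii) and (iii) into Eq. (A5) and use the definition (12):

$$\begin{aligned}h^\circ[\Psi]&\ge\tfrac12g_B|\alpha|^2R^3+2\,{\rm Re}\,\alpha^*\!\int dx\,\langle S_x|\theta\chi\rangle+K[\theta\chi]-o(R^{-3})\\&\ge\tfrac12g_R|\alpha|^2R^3-o(R^{-3}).\end{aligned}$$

With Eq. (A7), this proves Eq. (14).

### B. Equation (15)

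The bounds on $\phi_R$ follow from $K[\phi_R]\le CR^3$, Eq. (A4) and Eq. (9).

To compare two sizes, let $R'\ge R^2$ and $\phi=\phi_{R'}$. We place $I=(R'/R)^3[1-o(1)]$ disjoint cubes $\Box$ of side $R$ inside the cube of side $R'$. Positivity of $h_x$ gives

$$\tfrac12g_{R'}R'^3\ge\sum_\Box h^\circ[\psi_0+\phi].$$

By Eq. (A4), $\|(1+\rho/R)^{-1}\phi\|^2\le CIR^5$. In particular, the restrictions $\phi_\Box$ satisfy $\sum_\Box\|\phi_\Box\|^2\le CIR^5$.

The operator $h^\circ$ couples configurations in $\Box$ to other configurations only by moving one atom outside, through the tails of $k_x$. These tails stay negligible when multiplied by $1+\rho/R$, so the total coupling is $I$ times a negligible quantity. The configurations not in $\Box$ contribute a nonnegative diagonal term. We may therefore replace $\psi_0+\phi$ by $\psi_\Box+\phi_\Box$ in each term of the sum.

Now $\|\psi_\Box\|^2\le R^6/2$ and $\langle0|B_\Box^2|\psi_\Box\rangle=R^3[1+o(1)]$, while $\|\phi_\Box\|^2$ is $O(R^5)$ on average. Equation (14) then gives $g_{R'}\ge g_R-o(1)$ as $R\to\infty$, uniformly in $R'$ and $\varepsilon$. So the limit $g$ exists, and $g_R\le g+o(1)$.

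Conversely, $K$ does not connect copies of $\phi_R$ placed in different cubes. Using their sum in Eq. (12) gives $g_{kR}\le g_R$ for every positive integer $k$, so $g\le g_R$.

## Appendix IV: Derivation of Eq. (16)

Constants in this appendix may depend on $R$. Let $\hat\phi_\Box^\dagger$ create $\phi_R$ in the cube $\Box$ of a tiling, and set

$$\Phi=\prod_\Box\frac{1+n\hat\phi_\Box^\dagger}{(1+n^2\|\phi_R\|^2)^{1/2}}\,|0\rangle.$$

Let $t=\sqrt{n/Z}$. By Eq. (15), both $\mathcal N[\Phi]$ and $\int\|b_x\Phi\|^2dx$ are $O(t^4L^3)$. Operators that change the atom number by two have zero expectation in $\Phi$.

We define $\mathsf c=(1+t^2w^2)^{-1/2}$ and $\mathsf s=tw\,\mathsf c$. The trial state is $U\Phi$, where

$$U^\dagger c_{x\uparrow}U=c_\uparrow(\mathsf c_x)+c_\downarrow^\dagger(\mathsf s_x),\qquad U^\dagger c_{x\downarrow}U=c_\downarrow(\mathsf c_x)-c_\uparrow^\dagger(\mathsf s_x).$$

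It contains equal numbers of the two species. Its mean pair density is $n+O(n^2)$ and depends continuously on $n$.

Let

$$\kappa=\int_p\mathsf c_p\mathsf s_p=\frac tv-t^3\int_pw_p^3+O(t^5).$$

Since $X\mathsf s^2=t\,\mathsf{cs}$, the kinetic term of Eq. (3) has expectation $\frac12d\Gamma(X)[\Phi]+L^3[t\kappa+O(t^6)]$. For the interaction, normal ordering gives

$$U^\dagger c_{x\downarrow}c_{x\uparrow}U=c_{x\downarrow}c_{x\uparrow}+\kappa+Y_x,\qquad Y_x=r_x-c_\uparrow^\dagger(\mathsf s_x)c_\downarrow^\dagger(\mathsf s_x),$$

$$r_x=c_\downarrow(\mathsf c_x-\delta_x)c_\uparrow(\mathsf c_x)-c_\uparrow(\mathsf c_x-\delta_x)c_{x\downarrow}-\sum_\sigma c_\sigma^\dagger(\mathsf s_x)c_\sigma(\mathsf c_x).$$

Each left factor in $r_x$ has norm $O(t)$, so $\int\|r_x\Phi\|^2dx\le Ct^2\mathcal N[\Phi]=O(t^6L^3)$. The energy per unit volume consists of five contributions.

(i) The constants give $t\kappa-v\kappa^2=t^4\int_pw_p^3+O(t^6)$.

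(ii) The untransformed operator gives $K[\Phi]/L^3=n^2K[\phi_R]/R^3+O(t^8)$, because hopping between cubes has zero expectation.

(iii) In the cross terms containing $\kappa$, only the number-conserving part $2v\kappa\,d\Gamma(\mathsf{cs})$ contributes. It gives $O(t^6)$.

(iv) In $-b_x^\dagger Y_x+{\rm h.c.}$, we drop $r_x$ and replace $\mathsf s$ by $tw$. By the Cauchy-Schwarz inequality, the error is $O(t^5)$. The four atoms created or destroyed must belong to the same cube, so Eq. (10) gives $2n^2R^{-3}\,{\rm Re}\int\langle S_x|\phi_R\rangle\,dx+O(t^5)$.

(v) Anticommuting the creation operators in $-vY_x^\dagger Y_x$ gives $-vt^4Z^2+O(t^5)$.

By Eq. (10), contributions (i) and (v) add up to $\frac12g_Bn^2+O(t^5)$. With (ii), (iv) and the definition (12), the total is $\frac12g_Rn^2+O(n^{5/2})$. Adjusting the parameter $n$ by $O(n^2)$ to obtain the prescribed density proves Eq. (16).

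## References

[1] F. J. Dyson, Phys. Rev. **106**, 20 (1957).

[2] E. H. Lieb and J. Yngvason, Phys. Rev. Lett. **80**, 2504 (1998).

[3] N. Mokrzański, M. Napiórkowski, and J. Wojtkiewicz, arXiv:2602.16566.

[4] R. Haussmann, Z. Phys. B **91**, 291 (1993).

[5] P. Pieri and G. C. Strinati, Phys. Rev. B **61**, 15370 (2000).

[6] D. S. Petrov, C. Salomon, and G. V. Shlyapnikov, Phys. Rev. Lett. **93**, 090404 (2004).

[7] I. V. Brodsky, M. Yu. Kagan, A. V. Klaptsov, R. Combescot, and X. Leyronas, Phys. Rev. A **73**, 032724 (2006).

[8] A. Deltuva, Phys. Rev. A **96**, 022701 (2017); arXiv:1705.11158.

[9] S.-Y. Shiau, M. Combescot, and Y.-C. Chang, *Correlated Pair Approach to Composite Boson Scattering Lengths*, arXiv:1610.03212.

[10] X. Leyronas and R. Combescot, Phys. Rev. Lett. **99**, 170402 (2007).

[11] C. Hainzl and R. Seiringer, Lett. Math. Phys. **100**, 119 (2012).

[12] T. Moser and R. Seiringer, Math. Phys. Anal. Geom. **21**, 19 (2018).

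[13] Y. Goto, *Stability and Thermodynamic Limit of $N+M$ Fermion Systems with Point Interactions*, arXiv:2612.22150.

[14] E. H. Lieb, Phys. Rev. Lett. **62**, 1201 (1989).

[15] M. R. Christiansen, arXiv:2505.21167.

[16] D. Ruelle, *Statistical Mechanics: Rigorous Results* (Benjamin, New York, 1969).

[17] H. L. Cycon, R. G. Froese, W. Kirsch, and B. Simon, *Schrödinger Operators* (Springer, Berlin, 1987), Chap. 3.
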